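# Linear-Size Crossing Families in the Plane and in Higher Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be a set of $n$ points in general position in $\mathbb R^d$. A family of $(d-1)$-dimensional simplices spanned by $P$ is a *crossing family* if any two of its members are vertex-disjoint and their relative interiors intersect. We show that in the plane there is always a crossing family of at least $n/800$ segments. This answers a question raised in 1991 by Aronov, Erdős, Goddard, Kleitman, Klugerman, Pach and Schulman, and improves the bound $n/2^{O(\sqrt{\log n})}$ of Pach, Rubin and Tardos.

More generally, for every $d\ge2$ and $\varepsilon>0$, all but an $\varepsilon$-fraction of the $(d-1)$-simplices spanned by $P$ can be partitioned into $O(\varepsilon^{-d}n^{d-1})$ crossing families. Hence any $\delta$-fraction of these simplices contains a crossing family of size $\Omega(\delta^{d+1}n)$.

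## 1 Introduction

### 1.1 Background

**Crossing families.** How many pairwise crossing segments must $n$ points in general position in the plane determine? Aronov et al. [2] proved a lower bound of $\sqrt{n/12}$ and raised the question of whether the answer is linear in $n$. Their proof finds two *mutually avoiding* subsets, meaning that no line spanned by either subset meets the convex hull of the other. Valtr [16] showed that mutually avoiding subsets cannot be guaranteed beyond size $O(\sqrt n)$.

Pach, Rubin and Tardos [12] passed this barrier by allowing a small fraction of the spanned lines to meet the other hull. A recursive subdivision of such an *almost avoiding* pair gave them $n/2^{O(\sqrt{\log n})}$ pairwise crossing segments. To the best of our knowledge, this is the strongest previous lower bound. In the other direction, Aichholzer et al. [1] constructed point sets with no crossing family larger than $8\lceil n/41\rceil$.

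**Geometric graphs and hypergraphs.** The method of [12] also applies to a prescribed set of segments. Among any $n^{2-x}$ of them, for $x$ not too small, it finds $n^{1-O(\sqrt x)}$ that cross pairwise. Extremal problems for crossing simplices in higher dimensions were studied by Dey and Pach [7]. We know of no previous linear bound on crossing families of $(d-1)$-simplices in any dimension $d\geq 2$.

**Partitions into plane subgraphs.** Bose, Hurtado, Rivera-Campo and Wood [4] showed that a complete geometric graph with $k$ pairwise crossing edges can be partitioned into $n-k$ plane trees. They asked whether $cn$ plane subgraphs always suffice, for some constant $c<1$. Dumitrescu and Pach [8] confirmed this for point sets whose ratio of largest to smallest distance is $O(\sqrt n)$.

### 1.2 Our results

**Theorem 1.1.** *Any $n\ge2$ points in general position in the plane determine at least $n/800$ pairwise crossing segments.*

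The linear bound persists in every dimension, and it holds in a stronger form. Call a family of $(d-1)$-simplices an *avoiding family* if none of its members meets the hyperplane that supports another.

**Theorem 1.2.** *Let $d\ge2$ and $0<\varepsilon\le1$, and let $P$ be a set of $n\geq d$ points in general position in $\mathbb R^d$. Then all but at most $\varepsilon\binom nd$ of the $(d-1)$-simplices spanned by $P$ can be partitioned into $O(\varepsilon^{-d}n^{d-1})$ crossing families. The same holds for avoiding families.*

No crossing or avoiding family has more than $n/d$ members, so for fixed $\varepsilon<1$ the order $n^{d-1}$ is optimal. Taking $\varepsilon=\delta/2$ and applying the pigeonhole principle gives the following.

**Corollary 1.3.** *For $P$ as above and $0<\delta\leq 1$, any set of at least $\delta\binom nd$ of the $(d-1)$-simplices spanned by $P$ contains a crossing family, and also an avoiding family, of size $\Omega(\delta^{d+1}n)$.*

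In the plane this improves the bound $n^{1-O(\sqrt x)}$ of [12] to $\Omega(n^{1-3x})$. Theorem 1.1 also answers the question of Bose et al.

**Corollary 1.4.** *The edges of every complete geometric graph on $n\ge 2$ points in general position can be partitioned into at most $\frac{799}{800}n$ plane trees.*

**Proof overview.** Our proof resembles a step in Rubin's construction of weak $\varepsilon$-nets [13], whose counting argument we use in Lemma 2.2. Fix a simplicial partition of $P$, and call an edge *short* if its endpoints lie in the same part. A hyperplane through a short edge crosses few cells. By charging simplices to short edges, Rubin shows that few simplices are nearly coplanar with many short edges. In [13], this sparse set of "rich" simplices is the input to a reduction to one-dimensional problems on a few lines.

We apply a similar charging at all scales simultaneously, discard the rich simplices, and keep the others. Given $d$ parts, we assign to each simplex with one vertex in every part its *rank vector*, which records how many points of each part lie below its hyperplane. A maximal inequality shows that few simplices are rich at any scale. Around each remaining simplex, the rank vectors behave almost as if the parts were mutually avoiding. Consequently, the remaining simplices whose rank vectors lie on one diagonal line of the integer grid cross pairwise. No recursion is needed, so the losses that accumulate in [12] do not arise.

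Several other ingredients are known. Almost avoiding pairs come from [12]. The parametrization of hyperplanes by rank vectors is due to Bárány, Hubard and Jerónimo [3] and to Steiger and Zhao [15]. Lemma 2.3 is a variant of the packing lemma of Chazelle and Welzl [6]. The use of a maximal function to find points of Lipschitz behaviour is standard in analysis [9].

### 1.3 Paper organization

Section 2 collects the geometric tools. Section 3 proves Theorem 1.1 and Corollary 1.4 by an elementary argument that can be read independently. Section 4 derives Theorem 1.2 from a statement about $d$ parts, which is established in Section 5. Section 6 lists some remaining questions.

## 2 Geometric preliminaries

### 2.1 Basic notation

The constants in the $O(\cdot)$ and $\Omega(\cdot)$ notation depend only on $d$. We write $\|\cdot\|$ for the maximum norm. A set in $\mathbb R^d$ is in *general position* if any $d+1$ or fewer of its points are affinely independent.

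**Projections.** For $p=(p_1,\dots,p_d)$, let $p^\perp=(p_1,\dots,p_{d-1})$, and use the same notation for sets. We identify a non-vertical hyperplane with the affine function $g:\mathbb R^{d-1}\to\mathbb R$ whose graph it is, and put
$$g[p]:=g(p^\perp)-p_d .$$
The point $p$ lies *below* $g$ if $g[p]>0$, and *above* $g$ if $g[p]<0$.

**Orientations.** An *oriented hyperplane* is a non-constant affine function $h$ on $\mathbb R^d$, taken up to a positive factor. It assigns to each point $p$ the sign of $h(p)$, which is $-$, $0$ or $+$. A non-vertical hyperplane $g$ is always oriented by $p\mapsto g[p]$.

### 2.2 Matoušek's Simplicial Partition Theorem

**Theorem 2.1** (Matoušek [10])**.** *Let $P\subset\mathbb R^d$ have $n$ points, let $2\le m<n$ be an integer, and put $r=n/m$. Then $P$ can be partitioned into parts $P_i$ with $m\le|P_i|<2m$, each contained in a relatively open (possibly unbounded) simplex $S_i$, so that every hyperplane meets without containing only $O(r^{1-1/d})$ of the simplices $S_i$.*

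Suppose that $P$ is in general position and $m\ge d+1$, so that each $S_i$ is full-dimensional. Intersect $S_i$ with a large cube, move the facets slightly inwards, and perturb the vertices. This gives a polytope $\Delta_i\subset S_i$ with $O(1)$ vertices that contains $P_i$ in its interior. We call $\Delta_i$ the *cell* of $P_i$.

There are at most $r$ cells, and any hyperplane meets $O(r^{1-1/d})$ of them. After a generic perturbation, any $d-1$ vertices of distinct cells lie in a unique vertical hyperplane. Likewise, any $d-2$ such vertices and any two points of $P$ lie in a unique hyperplane.

The next lemma is the counting argument of [13]; see also [5, 14].

**Lemma 2.2.**

1. *Only $O(r^{d-1/d})$ ordered $d$-tuples of distinct cells can be met by a single vertical hyperplane.*
2. *For any distinct $x,y\in P$, only $O(r^{d-1-1/d})$ ordered $(d-1)$-tuples of distinct cells can be met by a single hyperplane through $x$ and $y$.*

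*Proof.* Write $\hat p=(p,1)\in\mathbb R^{d+1}$. For part 1, let $q=d$, and let $U$ consist of the vector $(0,\dots,0,1,0)$, which represents the vertical direction. For part 2, let $q=d-1$ and $U=(\hat x,\hat y)$.

Suppose that a hyperplane of the prescribed kind meets $q$ given cells, at points $z_1,\dots,z_q$. Then $D(z_1,\dots,z_q):=\det(U,\hat z_1,\dots,\hat z_q)$ vanishes. Since $D$ is affine in each argument, this value is a convex combination of the values of $D$ at $q$-tuples of vertices, one from each cell. These values therefore do not all have the same nonzero sign. Hence there are two tuples of vertices that agree outside a single position $j$ and whose values have a non-positive product.

It follows that the hyperplane determined by $U$ and the $q-1$ common vertices meets the $j$-th cell. There are $O(r^{q-1})$ choices of $j$, of the other cells, and of their vertices. Each choice leaves $O(r^{1-1/d})$ possibilities for the $j$-th cell. ∎

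### 2.3 A packing lemma

**Lemma 2.3.** *Let $S$ and $B$ be disjoint finite sets whose union is in general position in $\mathbb R^d$, with $|S|=d-q$ and $0\le q\le d-1$. Let $T\ge1$ be an integer, and assume that $q=0$ or $|B|\ge T+q$. Let $h$ be an oriented hyperplane containing $S$.*

*Then there are at least $T^q/q!$ sets $W\in\binom Bq$ such that some orientation of the hyperplane spanned by $S\cup W$ assigns the same sign as $h$ to all but at most $q(T+d)$ points of $B$.*

*Proof.* We use induction on $q$. For $q=0$, take $W=\emptyset$.

For $q\ge1$, choose an affine function $h'$ that vanishes on $S$ and is linearly independent of $h$. Put $h_\theta=h\cos\theta+h'\sin\theta$. For each $p\in B$ there is a smallest $\theta(p)\in[0,\pi)$ with $h_{\theta(p)}(p)=0$. Let $w$ be one of the $T$ points of $B$ with the smallest values of $\theta(\cdot)$, breaking ties arbitrarily.

The sign of $p$ can differ between $h$ and $h_{\theta(w)}$ only if $\theta(p)\le\theta(w)$. There are at most $T+d$ such points, since a hyperplane contains at most $d$ points of $B$.

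Apply the induction hypothesis to $S\cup\{w\}$, $B\setminus\{w\}$ and $h_{\theta(w)}$. It gives at least $T^{q-1}/(q-1)!$ suitable sets $W$ containing $w$. Each $W$ arises from at most $q$ of the $T$ choices of $w$. ∎

### 2.4 A maximal inequality

For $u\in\mathbb Z^k$, let $Q(u,R)=\{v\in\mathbb Z^k:\|v-u\|\le R\}$. The following is the discrete Hardy–Littlewood inequality.

**Lemma 2.4.** *Let $\mu$ be a finitely supported measure on $\mathbb Z^k$ of total mass $|\mu|$, and let $\lambda>0$. At most $5^k|\mu|/\lambda$ points $u\in\mathbb Z^k$ satisfy $\mu(Q(u,R))>\lambda R^k$ for some integer $R\ge1$.*

*Proof.* There are finitely many such points. Fix a witnessing cube for each of them. Go through these cubes in order of decreasing radius, and keep a cube if it is disjoint from all the cubes kept earlier.

Each point in question lies in $Q(u',2R')$ for some kept cube $Q(u',R')$. This enlarged cube has at most $(5R')^k$ points. Since the kept cubes are disjoint, the sum of $(R')^k$ over them is at most $|\mu|/\lambda$. ∎

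## 3 The planar case – proof of Theorem 1.1

**Definition.** For planar point sets $A$ and $B$, let $N(A,B)$ be the number of unordered pairs of points of $A$ whose line meets $\operatorname{conv}(B)$.

### 3.1 Crossing families between two sets

**Theorem 3.1.** *Let $A$ and $B$ be $m$-point sets that are strictly separated by a line and whose union is in general position. Then there is a crossing family of at least*
$$\frac{m^2-2N(A,B)-2N(B,A)}{2m-1}$$
*segments between $A$ and $B$.*

*Proof.* Assume that the separating line is vertical, with $A$ in the open left halfplane and $B$ in the open right halfplane. For a line $\ell$ through a point of $A$ and a point of $B$, put
$$\alpha(\ell):=|\{p\in A: p\text{ is above }\ell\}|,\qquad \beta(\ell):=|\{p\in B: p\text{ is below }\ell\}|.$$
A half-turn of the plane exchanges $A$ with $B$ and $\alpha$ with $\beta$, so the setup is symmetric. We use the following observation.

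($*$) *If $\ell\ne\ell'$ are two such lines and $\beta(\ell)=\beta(\ell')$, then one of them is above the other throughout the left halfplane. The lower line has the strictly larger value of $\alpha$.*

Indeed, suppose that one line were above the other throughout the right halfplane. It would have strictly larger $\beta$, because the lower line contains a point of $B$. So the two lines cross in the right halfplane. In the left halfplane, the upper line contains a point of $A$, which gives the second assertion.

In particular, distinct pairs $(a,b)\in A\times B$ have distinct vectors $(\alpha(ab),\beta(ab))$.

**Discarding the steep pairs.** Fix $a\in A$, and list $B$ as $b_0,\dots,b_{m-1}$ by increasing slope of $ab_j$. Then $\beta(ab_j)=j$. Call the pair $(a,b_j)$ *$A$-steep* if
$$\frac{\alpha(ab_{j'})-\alpha(ab_j)}{j'-j}\ge1\qquad\text{for some }j'\ne j.$$

As a line rotates counterclockwise about $a$, its value of $\alpha$ can increase only when it passes a point of $A$ to the left of $a$. Let $w_j(a)$ be the number of such points that it passes between $ab_j$ and $ab_{j+1}$. Then
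$$\alpha(ab_{j'})-\alpha(ab_j)\le w_j(a)+\dots+w_{j'-1}(a)\qquad\text{for }j<j'.\tag{1}$$
Each point counted spans with $a$ a line that meets $\operatorname{conv}(B)$. Each unordered pair is counted at most once, at its right endpoint. Hence $\sum_a\sum_jw_j(a)\le N(A,B)$.

Consider the indices $j$ whose steepness is witnessed by some $j'>j$. Take the smallest of them and form the interval $[j,j')$. Repeat with the smallest such index that is at least $j'$, and so on. These intervals are disjoint and cover all the indices in question. By (1), the length of each interval is at most its total $w$-weight. So there are at most $\sum_jw_j(a)$ such indices.

The same argument, run from right to left, handles the witnesses $j'<j$. Thus at most $2N(A,B)$ pairs are $A$-steep. Define *$B$-steep* pairs symmetrically; there are at most $2N(B,A)$ of them. Call all the remaining pairs *regular*.

**Regular pairs on a diagonal cross.** Let $(a,b)$ and $(a',b')$ be distinct regular pairs whose lines $\ell$ and $\ell'$ have the same value of $\alpha-\beta$. Then
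$$\alpha(\ell')-\alpha(\ell)=\beta(\ell')-\beta(\ell)=t\qquad\text{for some }t\ne0.$$
Let $\ell''$ be the line through $a$ and a point of $B$ that has $\beta(\ell'')=\beta(\ell')$.

Suppose that $t>0$. Since $(a,b)$ is not $A$-steep, we have $\alpha(\ell'')<\alpha(\ell)+t=\alpha(\ell')$. By ($*$), the line $\ell''$ is above $\ell'$ in the left halfplane, so $a$ is above $\ell'$. If $t<0$, the same reasoning gives $\alpha(\ell'')>\alpha(\ell')$, so $a$ is below $\ell'$.

By symmetry, $b$ is below $\ell'$ if $t>0$, and above $\ell'$ if $t<0$. In both cases $\ell'$ strictly separates $a$ from $b$. Exchanging the two pairs shows that $\ell$ strictly separates $a'$ from $b'$. Therefore the segments $ab$ and $a'b'$ cross.

Since $\alpha-\beta$ takes at most $2m-1$ values, the theorem follows by the pigeonhole principle. ∎

### 3.2 Choosing the two sets

For $n\le800$ a single segment suffices. Assume that $n>800$, put $m=\lfloor n/64\rfloor$, and keep $64m$ of the points.

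We use three levels of the classical four-way partition tree; cf. [17]. Given $4q$ points in general position, first halve them by a line. By the discrete ham-sandwich theorem [11], a second line halves both halves, and both lines can be chosen to avoid the points. Each of the four open quadrants then contains $q$ points, and any line meets at most three of the quadrants.

Three rounds of this construction produce $64$ parts of size $m$. Any two parts are strictly separated by a line, and any line meets the convex hulls of at most $27$ parts. A line through two points of one part therefore meets at most $26$ other hulls. Summing over ordered pairs of distinct parts gives
$$\sum_{A\ne B}N(A,B)\le64\cdot26\binom m2\le64\cdot13\,m^2 .$$
There are $32\cdot63$ unordered pairs of parts, so one of them satisfies $N(A,B)+N(B,A)\le\frac{26}{63}m^2$. By Theorem 3.1, there is a crossing family of size at least
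$$\frac{11}{126}\,m\ \ge\ \frac{11(n-63)}{8064}\ \ge\ \frac n{800}.$$
This proves Theorem 1.1. ∎

### 3.3 Proof of Corollary 1.4

We recall the argument of [4]. Let $v_1w_1,\dots,v_kw_k$ be pairwise crossing segments with $k\ge n/800$, and let $V$ be the set of their endpoints. The tree $T_i$ consists of

- the edge $v_iw_i$,
- the edges from $v_i$ to the points of $V$ on the left of the directed line $v_iw_i$, and
- the edges from $w_i$ to the points of $V$ on its right.

This tree is plane, because its two stars lie in opposite halfplanes.

Let $p$ and $q$ be endpoints of the $i$-th and $j$-th segments, which cross at a point $o$. The edge $pq$ belongs to $T_i$ exactly when the triple $(p,o,q)$ is counterclockwise, and to $T_j$ exactly when $(q,o,p)$ is counterclockwise. So the $k$ trees partition the edges on $V$.

Add the other $n-2k$ points one at a time, each with the star that joins it to all earlier points. This gives $n-k$ plane trees in total. ∎

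## 4 Proof of Theorem 1.2

**The setup.** Let $m\ge d+1$, and let $A_1,\dots,A_d\subset\mathbb R^d$ be pairwise disjoint sets whose union is in general position, with $m\le|A_j|\le2m$. Suppose that each $A_j$ lies in the interior of a compact convex set $\Delta_j$, and that no vertical hyperplane meets all of $\Delta_1,\dots,\Delta_d$. We call such a configuration a *separated tuple*. A simplex is *colourful* if it has exactly one vertex in each $A_j$.

**Definition.** For $x\in A_i$, let $I(x)$ be the set of all $y\in A_i\setminus\{x\}$ such that some hyperplane through $x$ and $y$ meets every $\Delta_j$ with $j\ne i$. Put
$$N(A_1,\dots,A_d):=\sum_{i=1}^d\sum_{x\in A_i}|I(x)|.$$

The following analogue of Theorem 3.1 is proved in Section 5.

**Theorem 4.1.** *In a separated tuple, all but $O\big(m^{d-2}N(A_1,\dots,A_d)\big)$ of the colourful simplices can be partitioned into $O(m^{d-1})$ crossing families. The same holds for avoiding families.*

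To deduce Theorem 1.2, let $m=\lfloor c\,\varepsilon^dn\rfloor$, where $0<c<1$ is a sufficiently small constant depending on $d$. If $m\le d$, then $n=O(\varepsilon^{-d})$, and the partition into singletons suffices.

Otherwise, take the parts and cells of Section 2.2. Note that
$$\frac1{c\varepsilon^{d}}\le r=\frac nm\le\frac2{c\varepsilon^{d}}.$$
Apply Theorem 4.1 to every $d$-tuple of distinct parts that, with its cells, forms a separated tuple. For each choice of parts, we use a single ordering. This produces
$$O(r^dm^{d-1})=O(rn^{d-1})=O(\varepsilon^{-d}n^{d-1})$$
families. Three kinds of simplices are left out.

1. *Simplices with two vertices in the same part.* There are $O(mn^{d-1})=O(n^d/r)$ of them.

2. *Simplices whose $d$ distinct cells are met by a vertical hyperplane.* By Lemma 2.2(1), there are $O(r^{d-1/d}m^d)=O(n^dr^{-1/d})$ of them.

3. *The exceptional simplices of Theorem 4.1.* There are $O(nm)$ ordered pairs $(x,y)$ that lie in a common part. By Lemma 2.2(2), each such pair contributes to $N(A_1,\dots,A_d)$ for $O(r^{d-1-1/d})$ tuples. The number of exceptional simplices is therefore
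$$O\big(m^{d-2}\cdot nm\cdot r^{d-1-1/d}\big)=O(n^dr^{-1/d}).$$

Altogether $O(c^{1/d}\varepsilon n^d)$ simplices are left out. This is at most $\varepsilon\binom nd$ if $c$ is small enough. ∎

## 5 Decomposing the colourful simplices – proof of Theorem 4.1

Fix a separated tuple. We will repeatedly use the following consequence of separation.

**Observation 5.1.** *Every nonzero affine function $f$ on $\mathbb R^{d-1}$ has a constant nonzero sign on $A_j^\perp$ for some $j$. If $f(x^\perp)=0$ for some $x\in A_i$, then necessarily $j\ne i$.*

Indeed, if $f$ is not constant, then its zero set lifts to a vertical hyperplane, which misses some $\Delta_j$.

### 5.1 Rank vectors

**Definition.** For an oriented hyperplane $h$, let $\operatorname{rk}_j(h)$ be the number of points of $A_j$ with a positive sign, and let
$$\operatorname{rk}(h)=(\operatorname{rk}_1(h),\dots,\operatorname{rk}_d(h)).$$
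We write $\operatorname{rk}_{-i}(h)\in\mathbb Z^{d-1}$ for this vector with its $i$-th coordinate deleted.

By separation, a colourful simplex $\sigma$ spans a non-vertical hyperplane $g_\sigma$. We put $\operatorname{rk}(\sigma):=\operatorname{rk}(g_\sigma)$, so that $\operatorname{rk}_j(\sigma)$ counts the points of $A_j$ below $g_\sigma$.

**Lemma 5.2.** *Distinct colourful simplices $\sigma,\sigma'$ have distinct rank vectors. If they share their vertex in $A_i$, then $\operatorname{rk}_{-i}(\sigma)\ne\operatorname{rk}_{-i}(\sigma')$.*

*Proof.* By general position, $g_\sigma\ne g_{\sigma'}$. By Observation 5.1, we may assume that $g_\sigma>g_{\sigma'}$ on some $A_j^\perp$, where $j\ne i$ in the second case. Every point of $A_j$ that lies on or below $g_{\sigma'}$ is then below $g_\sigma$. One point of $A_j$ lies on $g_{\sigma'}$, so $\operatorname{rk}_j(\sigma)>\operatorname{rk}_j(\sigma')$. ∎

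### 5.2 Interpolating between rank vectors

We need to move a hyperplane continuously while keeping control of its ranks. For this purpose we smooth the ranks.

By general position and compactness, there is $\kappa>0$ such that no hyperplane passes within distance $\kappa$ of $d+1$ points of $\bigcup_jA_j$, and such that $\Delta_j$ contains the $\kappa$-neighbourhood of $A_j$. Fix an increasing homeomorphism $\varphi:\mathbb R\to(0,1)$ with
$$\varphi(0)=\tfrac12,\qquad \varphi(-\kappa)\le\tfrac1{8m},\qquad \varphi(\kappa)\ge1-\tfrac1{8m}.$$
For a non-vertical hyperplane $g$, define
$$\rho_j(g):=\sum_{p\in A_j}\varphi(g[p]).$$
Since $|g[p]|$ is at least the distance from $p$ to $g$, the following properties hold.

- **(R1)** $|\rho_j(g)-\operatorname{rk}_j(g)|\le d+1$.
- **(R2)** If $g$ meets $\operatorname{conv}(A_j)$, then $\frac12\le\rho_j(g)\le|A_j|-\frac12$.
- **(R3)** If $\frac12\le\rho_j(g)\le|A_j|-\frac12$, then $g$ meets $\Delta_j$.
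- **(R4)** If $g>g'$ on $A_j^\perp$, then $\rho_j(g)>\rho_j(g')$.

For (R3), note that a hyperplane which misses $\Delta_j$ has $\rho_j\le\frac14$ or $\rho_j\ge|A_j|-\frac14$.

The next lemma is a version of the theorem of [3]. We include its short proof.

**Lemma 5.3.** *Let $x\in A_i$, and let $\mathcal G_x\cong\mathbb R^{d-1}$ be the space of non-vertical hyperplanes through $x$. Then $\Phi_x:=(\rho_j)_{j\ne i}$ is a homeomorphism from $\mathcal G_x$ onto the open box $\prod_{j\ne i}(0,|A_j|)$.*

*Proof.* The map is continuous, and it is injective by Observation 5.1 and (R4). By invariance of domain, it is a homeomorphism onto an open subset of the box. Since the box is connected, it remains to show that the image is closed in it.

Let $g_1,g_2,\ldots\in\mathcal G_x$ be such that $\Phi_x(g_s)$ converges to a point of the box. Suppose that this sequence is unbounded. After passing to a subsequence that tends to infinity, we may assume that the normalized differences $g_s-g_1$ converge to a nonzero affine function $f$ with $f(x^\perp)=0$. By Observation 5.1, $f$ has a constant nonzero sign on $A_j^\perp$ for some $j\ne i$. Then $\rho_j(g_s)$ tends to $0$ or to $|A_j|$, a contradiction.

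So the sequence has a convergent subsequence, and the limit of $\Phi_x(g_s)$ lies in the image. ∎

**Lemma 5.4.** *Let $\sigma$ be a colourful simplex with vertex $x\in A_i$. Let $G$ be a non-vertical hyperplane that meets every $\operatorname{conv}(A_j)$, and put $R=\|\operatorname{rk}(G)-\operatorname{rk}(\sigma)\|$. Suppose that $y\in A_i\setminus\{x\}$ satisfies one of the following conditions:*

- **(a)** *$G[x]\le0$, $\ G[y]>0$, and $g_\sigma[y]\le0$;*
- **(b)** *$G[x]\ge0$, $\ G[y]\le0$, and $g_\sigma[y]>0$.*

*Then $y\in I(x)$, and there is a non-vertical hyperplane $g$ through $x$ and $y$ with*
$$\|\operatorname{rk}_{-i}(g)-\operatorname{rk}_{-i}(\sigma)\|\le R+2d+2 .$$

*Proof.* By Lemma 5.3, there is $g^*\in\mathcal G_x$ with $\rho_j(g^*)=\rho_j(G)$ for all $j\ne i$. Put $f=g^*-G$. By Observation 5.1 and (R4), either $f=0$, or $f$ has a constant nonzero sign on $A_i^\perp$. Moreover, $f(x^\perp)=-G[x]$.

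In case (a) it follows that $f\ge0$ on $A_i^\perp$, so $g^*[y]>0\ge g_\sigma[y]$. In case (b) it follows that $f\le0$ on $A_i^\perp$, so $g^*[y]\le0<g_\sigma[y]$.

The preimage under $\Phi_x$ of the straight segment from $\Phi_x(g_\sigma)$ to $\Phi_x(g^*)$ is a path in $\mathcal G_x$. In both cases, some hyperplane $g$ on this path satisfies $g[y]=0$.

For every $j\ne i$, the value $\rho_j(g)$ lies between $\rho_j(g_\sigma)$ and $\rho_j(G)$. By (R2) and (R3), $g$ meets $\Delta_j$, so $y\in I(x)$. Two applications of (R1) give the bound on the ranks. ∎

### 5.3 Discarding the rich simplices

Fix $x\in A_i$, and let $B=\bigcup_{j\ne i}A_j$. We define a measure $\mu_x$ on $\mathbb Z^{d-1}$ as follows. For each $y\in I(x)$, each $W\in\binom B{d-2}$, and each of the two orientations $h$ of the hyperplane spanned by $\{x,y\}\cup W$, place a unit mass at $\operatorname{rk}_{-i}(h)$. Then
$$|\mu_x|=O\big(m^{d-2}|I(x)|\big).\tag{2}$$
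Let $\lambda>0$ be the constant given by
$$\lambda^{-1}=2^{d}\,(d-2)!\,(2d^2)^{d-1}.$$

**Definition.** A colourful simplex $\sigma$ is *rich* at its vertex $x\in A_i$ if
$$\mu_x\big(Q(\operatorname{rk}_{-i}(\sigma),R)\big)>\lambda R^{d-1}\qquad\text{for some integer }R\ge1.$$
It is *regular* if it is rich at none of its vertices.

**Lemma 5.5.** *All but $O\big(m^{d-2}N(A_1,\dots,A_d)\big)$ of the colourful simplices are regular.*

*Proof.* By Lemma 5.2, the colourful simplices with vertex $x\in A_i$ have distinct vectors $\operatorname{rk}_{-i}$. By Lemma 2.4 and (2), only $O(m^{d-2}|I(x)|)$ of them are rich at $x$. Now sum over all $x$. ∎

If the sets $A_j$ were perfectly avoiding, then the side of a hyperplane on which $x\in A_i$ lies would be determined by the $i$-th rank alone. The next lemma shows that this is nearly true around a regular simplex, at every scale.

**Lemma 5.6.** *Let $\sigma$ be a regular simplex with vertex $x\in A_i$. Let $G$ be a non-vertical hyperplane that meets every $\operatorname{conv}(A_j)$, and put $R=\|\operatorname{rk}(G)-\operatorname{rk}(\sigma)\|$.*

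- **(a)** *If $x$ lies on or above $G$, then $\operatorname{rk}_i(G)\le\operatorname{rk}_i(\sigma)+R/4$.*
- **(b)** *If $x$ lies on or below $G$, then $\operatorname{rk}_i(G)\ge\operatorname{rk}_i(\sigma)-R/4$.*

*Proof.* Let $s=\operatorname{rk}_i(G)-\operatorname{rk}_i(\sigma)$ in case (a), and $s=\operatorname{rk}_i(\sigma)-\operatorname{rk}_i(G)$ in case (b). We must show that $s\le R/4$. We may assume that $s\ge1$, and hence that $1\le R\le2m$.

In case (a), at least $s$ points of $A_i$ lie below $G$ but not below $g_\sigma$. In case (b), at least $s$ points of $A_i$ lie below $g_\sigma$ but not below $G$. In neither case is $x$ one of these points. Each such point $y$ satisfies the corresponding condition of Lemma 5.4. So $y\in I(x)$, and the lemma supplies a hyperplane $g$ through $x$ and $y$.

Apply Lemma 2.3 to $g$, with $S=\{x,y\}$, $q=d-2$ and $T=\lceil R/2\rceil$. Its hypothesis holds: either $q=0$, or $d\ge3$ and $|B|\ge2m\ge T+q$. We obtain at least $(R/2)^{d-2}/(d-2)!$ sets $W$. Each of them contributes a unit of mass to $\mu_x$ whose distance from $\operatorname{rk}_{-i}(\sigma)$ is at most
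$$R+2d+2+(d-2)(R+d)=(d-1)R+d^2+2\le2d^2R .$$

Different points $y$ contribute different units of mass. Since $\sigma$ is not rich at $x$,
$$s\cdot\frac{(R/2)^{d-2}}{(d-2)!}\ \le\ \mu_x\big(Q(\operatorname{rk}_{-i}(\sigma),2d^2R)\big)\ \le\ \lambda\,(2d^2R)^{d-1}.$$
By the choice of $\lambda$, this gives $s\le R/4$. ∎

### 5.4 Wrap-up

Fix a vector $e\in\{-1,1\}^d$. Put two regular simplices in the same class if their rank vectors differ by a multiple of $e$. All rank vectors lie in $\{0,\dots,2m\}^d$, so there are $O(m^{d-1})$ classes.

By Lemma 5.5, it suffices to show that the classes are avoiding families when $e=(1,\dots,1)$, and crossing families when $e=(1,-1,\dots,-1)$.

Let $\sigma$ and $\sigma'$ be distinct members of one class, with vertices $a_i,a_i'\in A_i$. By Lemma 5.2,
$$\operatorname{rk}(\sigma')-\operatorname{rk}(\sigma)=te\qquad\text{for some integer }t\ne0.$$
Apply Lemma 5.6 to $\sigma$ and $G=g_{\sigma'}$, for which $R=|t|$. It shows that
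$$a_i\text{ is below }g_{\sigma'}\text{ if }te_i>0,\qquad a_i\text{ is above }g_{\sigma'}\text{ if }te_i<0.\tag{3}$$
In particular, $\sigma$ and $\sigma'$ are vertex-disjoint.

**Avoiding families.** Let $e=(1,\dots,1)$. By (3), all the vertices of $\sigma$ lie strictly on one side of $g_{\sigma'}$, so $\sigma$ does not meet that hyperplane. The same holds with the two simplices exchanged.

**Crossing families.** Let $e=(1,-1,\dots,-1)$, and suppose that the relative interiors of $\sigma$ and $\sigma'$ are disjoint. Then some hyperplane $G$ weakly separates the two simplices. It meets each segment $a_ja_j'\subset\operatorname{conv}(A_j)$, so it is not vertical. After exchanging the simplices if necessary, $\sigma$ lies on or above $G$, and $\sigma'$ lies on or below $G$. Put
$$M:=\max\big\{\|\operatorname{rk}(G)-\operatorname{rk}(\sigma)\|,\ \|\operatorname{rk}(G)-\operatorname{rk}(\sigma')\|\big\}.$$
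Applying Lemma 5.6(a) to $\sigma$ and Lemma 5.6(b) to $\sigma'$ gives
$$\operatorname{rk}_i(\sigma')-\frac M4\ \le\ \operatorname{rk}_i(G)\ \le\ \operatorname{rk}_i(\sigma)+\frac M4\qquad\text{for all }i.\tag{4}$$

We have $|\operatorname{rk}_i(\sigma')-\operatorname{rk}_i(\sigma)|=|t|$ for every $i$. By (4), $\operatorname{rk}_i(G)$ is therefore within $|t|+M/4$ of both of these ranks. Hence $M\le|t|+M/4$, that is, $M\le\frac43|t|$.

On the other hand, $e$ has coordinates of both signs, so $\operatorname{rk}_i(\sigma')-\operatorname{rk}_i(\sigma)=|t|$ for some $i$. For this $i$, inequality (4) gives $|t|\le M/2\le\frac23|t|$, which is impossible.

Thus $\sigma$ and $\sigma'$ cross. This proves Theorem 4.1, and with it Theorem 1.2. ∎

## 6 Concluding remarks

- Theorem 1.1 and the construction of [1] place the optimal planar constant between $1/800$ and $8/41$. We have not tried to optimize it. Better choices of the pair $(A,B)$ in Theorem 3.1 would improve the lower bound.

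- The exponent of $\delta$ in Corollary 1.3 cannot be smaller than $1$. To see this, take all the simplices that contain at least one of $\lceil\delta n\rceil$ fixed points. We do not know the right exponent.

- In the plane, Corollary 1.3 says that a geometric graph with no $k$ pairwise crossing edges has $O(k^{1/3}n^{5/3})$ edges. This is useful only for large $k$, and it does not address the conjectured linear bound for fixed $k$.

- Our proof relies on each simplex spanning a hyperplane. It would be interesting to decide whether crossing families of linear size also exist for $j$-dimensional simplices with $d/2\le j\le d-2$. The first such case is that of triangles in $\mathbb R^4$.
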